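# On the Penrose inequality in 3-manifolds with positive cosmological constant

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a sharp Riemannian Penrose inequality for positive cosmological constant. In a compact 3-manifold with scalar curvature at least $2\Lambda>0$, bounded by outermost black hole horizons, the area $A_b$ of any horizon and the area $A_c$ of the smallest interior minimal surface satisfy $A_b+\sqrt{A_bA_c}+A_c\le 12\pi/\Lambda$. For strictly stable horizons, equality forces a Schwarzschild–de Sitter region. The proof constructs an inverse mean curvature flow in closed manifolds.

## 1. Introduction

A time-symmetric slice of a space-time with cosmological constant $\Lambda$ and nonnegative energy density is a Riemannian 3-manifold with scalar curvature $R\ge 2\Lambda$. If $\Lambda=0$ and the slice is asymptotically Schwarzschild, its mass can be read off from the constant mean curvature spheres which Huisken and Yau [HY] constructed and Qing and Tian [QT] proved to be unique. One purpose of that foliation, named in [QT], is Bray's plan [Br] to prove the Penrose inequality by following the Hawking mass from the horizon to infinity.

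For $\Lambda>0$, the observed sign, there is no such infinity. We normalize $\Lambda=3$. The model is the Schwarzschild–de Sitter metric
$$
g_m=\Big(1-r^2-\frac{2m}r\Big)^{-1}dr^2+r^2g_{S^2},\qquad r_b\le r\le r_c,\tag{1.1}
$$
where $0<m<1/\sqrt{27}$ and $r_b<r_c$ are the positive roots of $r-r^3=2m$. Its constant mean curvature spheres run from a stable minimal sphere, the black hole horizon, to a minimal sphere of index one, the cosmological horizon. The radii satisfy $r_b^2+r_br_c+r_c^2=1$.

**Definition 1.1.** A compact connected oriented Riemannian 3-manifold $(M,g)$ with nonempty boundary is an *exterior region* if each component of $\partial M$ is a minimal surface which minimizes area among $C^2$-nearby surfaces in $M$, and the interior of $M$ contains no closed embedded stable minimal surface. We set
$$
A_c=\inf\{|\Gamma|:\ \Gamma\text{ is a closed embedded minimal surface in the interior of }M\}.
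$$

The double of (1.1) across $\{r=r_c\}$ is an example. Others arise by cutting a generic 3-sphere with $R\ge6$ along a maximal disjoint family of stable minimal spheres. Our main theorem is the following.

**Theorem 1.1.** *Suppose that $(M,g)$ is an exterior region with $R\ge6$, and that $\Sigma_b$ is any component of $\partial M$, with area $A_b$. Then $A_c$ is attained by a connected two-sided minimal surface of index one, $A_c>A_b$, and*
$$
A_b+\sqrt{A_bA_c}+A_c\le4\pi.\tag{1.2}
$$
*Equality holds in the double of (1.1) for every $m$.*

**Theorem 1.2.** *Suppose in addition that $\partial M$ is strictly stable and that equality holds in (1.2). Then $\Sigma_b$ and a minimal sphere of area $A_c$ bound a region isometric to (1.1).*

To recognize (1.2) as a Penrose inequality, define for $R\ge6\lambda$ the Hawking mass
$$
m_\lambda(\Sigma)=\mu_\lambda(|\Sigma|)-\frac{|\Sigma|^{1/2}}{(16\pi)^{3/2}}\int_\Sigma H^2,\qquad
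\mu_\lambda(A)=\sqrt{\frac A{16\pi}}\Big(1-\frac{\lambda A}{4\pi}\Big).
$$
Every centered sphere in (1.1) has $m_1=m$. Since $A_c>A_b$, (1.2) is equivalent to
$$
\mu_1(A_c)\ \ge\ \sqrt{\frac{A_b}{16\pi}}\Big(1-\frac{A_b}{4\pi}\Big).
$$
Thus the mass measured on the cosmological horizon is at least the mass of each black hole.

For $\Lambda=0$ the Penrose inequality is due to Huisken and Ilmanen [HI] and Bray [Br2]. For $\Lambda<0$ see [LN] and the recent preprint [O]. For $\Lambda>0$ the problem goes back to Boucher, Gibbons and Horowitz [BGH], who applied Geroch's monotonicity to cosmological horizons (see also [G]). That argument gives (1.2) if a smooth inverse mean curvature flow happens to run from $\Sigma_b$ onto a minimal surface.

The two ends of (1.2) are known. The bound $A_b\le4\pi/3$ follows from stability, and its rigidity is proved in [BBN]. The bound $4\pi$ for the smallest minimal surface of a closed manifold, which plays the part of the positive mass theorem, is due to Marques and Neves [MN] and Song [S1]. Máximo and Nunes [MNu] proved a local rigidity theorem for (1.1). Static and electrostatic metrics are studied in [BM] and [CLS], and other mass invariants for $\Lambda>0$ are introduced in [ABM]. We know of no earlier proof of (1.2) for general metrics.

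The difficulty resembles the drifting of spheres in [QT]: one does not know beforehand where the outer surface lies, and a wrong choice gives a wrong mass. Brendle, Marques and Neves [BMN] found metrics on the hemisphere with $R\ge6$ which are round near the equator and have $R>6$ at some point. A thin neck carrying a stable minimal sphere can be attached at that point, while the equator keeps area $4\pi$ and index one. So (1.2) fails for an arbitrary pair of horizons. Moreover, the weak flow of [HI] cannot be used as it stands, because in a closed manifold it jumps at once to the whole manifold.

There are two new steps in our proof. First, we let the flow jump only to regions that can be reached through surfaces of area at most a given number $a$. We show that this flow exists until its area reaches $a$, and that it is a genuine weak flow in a suitable complete manifold. Min-max theory guarantees that the flow can start whenever $A_b<a<A_c$. Second, the jumps over other black holes used in [HI] raise the area, which for $\Lambda>0$ can lower the Hawking mass. We instead replace every black hole by a long capped neck, losing arbitrarily little scalar curvature and creating no minimal surface of bounded area.

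Note that the total area of $\partial M$ cannot replace $A_b$ in (1.2), as the double of (1.1) shows. We do not claim that the surface attaining $A_c$ is always a sphere.

Section 2 introduces area barriers, and Section 3 constructs the flow. Section 4 closes up the horizons by means of constant mean curvature collars. Both theorems are proved in Section 5.

## 2. Area barriers

Let $(N,g)$ be a closed connected Riemannian 3-manifold. Sets have finite perimeter and are taken modulo null sets. We write $|E|$ for volume and $P(E)$ for perimeter. The *support* of $E$ consists of the points all of whose neighborhoods meet $E$ in positive volume. We will often use
$$
P(E\cap F)+P(E\cup F)\le P(E)+P(F).\tag{2.1}
$$
It is applied to sweepouts in a similar way in [CL].

For $E\subset F$, a *path* from $E$ to $F$ is an $L^1$-continuous family $(G_\theta)_{0\le\theta\le1}$ with $G_0=E$, $G_1=F$ and $E\subset G_\theta\subset F$. Define
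$$
w(E,F)=\inf_{\text{paths}}\ \sup_\theta P(G_\theta),\qquad \mathcal A(E)=\{F\supset E:\ w(E,F)\le a\},
$$
where $a>0$ is fixed. Concatenating paths shows that $F\in\mathcal A(E)$ implies $\mathcal A(F)\subset\mathcal A(E)$. We call $E$ an *$a$-hull* if $P(E)<a$ and $P(F)\ge P(E)$ for all $F\in\mathcal A(E)$.

The first lemma is an elementary form of the interpolation used in min-max theory [P].

**Lemma 2.1.** *Given $F_0$ and $\eta>0$, there is $\beta>0$ with the following property. If $E\subset F$, one of the two sets is $F_0$, and $|F\setminus E|<\beta$, then*
$$
w(E,F)<\max\{P(E),P(F)\}+\eta .
$$

*Proof.* Choose $r$ so that every ball $B$ of radius at most $2r$ has $P(B)<\eta/4$ and $P(F_0;B)<\eta/4$. Cover $N$ by balls $B_r(x_i)$, $1\le i\le k$, and put $\beta=r\eta/(4k)$. By the coarea formula there are concentric balls $B_i$, with radii in $(r,2r)$, whose boundaries carry no perimeter of $E$ or $F$ and meet the density-one points of $F\setminus E$ in total area at most $\eta/4$. Any set between $E$ and $F$ then has perimeter at most $\eta/4$ on $\bigcup\partial B_i$.

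Let $Q_i=B_i\setminus\bigcup_{j<i}\overline{B_j}$ and $d_i=P(F;Q_i)-P(E;Q_i)$. Replace $E$ by $F$ in one cell at a time, in order of increasing $d_i$. In this order the partial sums of the $d_i$ never exceed $\max\{0,\sum d_i\}$. Within $Q_i$, make the replacement continuously by adding $F\cap Q_i\cap B_\rho(x_i)$ with $\rho$ increasing. Meanwhile the perimeter in $Q_i$ is at most
$$
P(E;Q_i)+P(F;Q_i)+\eta/4\le\max\{P(E;Q_i),P(F;Q_i)\}+\eta/2 .
$$
Summing the contributions proves the lemma. ∎

**Lemma 2.2.** *The class $\mathcal A(E)$ is compact in $L^1$.*

*Proof.* Its members have perimeter at most $a$, so it suffices to show that it is closed. Let $F_j\in\mathcal A(E)$ converge to $F$, and let $\eta>0$. Take a path $G_\theta$ from $E$ to $F_j$ with perimeter at most $a+\eta$. The sets $G_\theta\cup F$ lie between $F$ and $F\cup F_j$. So for large $j$, lower semicontinuity gives $P(G_\theta\cup F)\ge P(F)-\eta$ for all $\theta$. By (2.1), the path $G_\theta\cap F$ from $E$ to $F_j\cap F$ has perimeter at most $a+2\eta$. Lemma 2.1 continues it to $F$ with perimeter at most $a+3\eta$. ∎

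**Lemma 2.3.** *Suppose that $P(D)<a$, that $f\ge0$ is smooth, and that $F$ minimizes $\mathcal F(G)=P(G)-\int_Gf$ on $\mathcal A(D)$.*

(a) *If $D\subset G\subset F'$ for some $F'\in\mathcal A(D)$, then $\mathcal F(G)\ge\mathcal F(F)$.*

(b) *If $P(F)<a$, then $F$ is an $a$-hull. If also $D$ is smooth, then $\partial F$ is embedded and $C^{1,1}$. It is smooth with mean curvature $f$ away from $\partial D$, and has the mean curvature of $\partial D$ almost everywhere on $\partial F\cap\partial D$.*

*Proof.* (a) Let $G'$ minimize $\mathcal F$ among all sets between $D$ and $F'$, and let $G_\theta$ be a path from $D$ to $F'$. Since $f\ge0$, we have $P(G_\theta\cup G')\ge P(G')$. Hence $P(G_\theta\cap G')\le P(G_\theta)$. Thus $G'\in\mathcal A(D)$, and $\mathcal F(G)\ge\mathcal F(G')\ge\mathcal F(F)$.

(b) The first claim follows from $\mathcal A(F)\subset\mathcal A(D)$ and $f\ge0$. Now let $G\supset D$ with $|G\setminus F|$ small. If $\mathcal F(G\cup F)<\mathcal F(F)$, then Lemma 2.1 gives $G\cup F\in\mathcal A(F)$, a contradiction. Also $\mathcal F(G\cap F)\ge\mathcal F(F)$ by (a). So $\mathcal F(G)\ge\mathcal F(F)$ by (2.1). Thus $F$ solves the usual obstacle problem in small balls, and the rest is the standard regularity theory for that problem ([HI, Theorem 1.3], [BK]). ∎

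We also need the usual density estimate.

**Lemma 2.4.** *Suppose that $x$ is in the support of $F$, that $f\ge0$, and that $P(F)\le P(F\setminus B_\rho(x))+\int_{F\cap B_\rho(x)}f$ for $\rho<r$. If $r$ and $\|f\|_{L^3(B_r(x))}$ are small, then $|F\cap B_r(x)|\ge cr^3$. The constants depend only on the metric near $x$.*

*Proof.* Put $v(\rho)=|F\cap B_\rho(x)|>0$. For almost every $\rho$,
$$
c\,v^{2/3}\le P(F\cap B_\rho(x))\le2v'+\|f\|_{L^3(B_r(x))}\,v^{2/3}.
$$
Absorb the last term and integrate. ∎

The number $W=w(\emptyset,N)$ is the Almgren–Pitts width of $N$; see [Z] for the passage from $L^1$-continuous families to discrete ones. We quote two facts about it.

**Theorem 2.5** ([P], [Z], [MR, Theorem A]). *Suppose that $N$ is oriented.*

(a) *$N$ contains a closed embedded minimal surface of area at most $W$.*

(b) *Among closed connected embedded minimal surfaces, with one-sided ones counted twice, there is one of least area. Either it is stable, or it is two-sided with index one and area $W$.*

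## 3. Inverse mean curvature flow

We first recall the theory of Huisken and Ilmanen. Let $(U,\tilde g)$ be a complete connected noncompact 3-manifold which is a metric cone outside a compact set. A set $E\Subset U$ is a *minimizing hull* if $P(G)\ge P(E)$ whenever $E\subset G\Subset U$. It is *strictly* minimizing if equality forces $G=E$.

Let $E_0$ be a connected open minimizing hull with $C^{1,1}$ boundary. By [HI, §§1–6] there is a proper locally Lipschitz function $u\ge0$, vanishing on $E_0$, whose sublevel sets $E_t=\{u<t\}$, $t>0$, have the following properties.

**(F1)** $E_t$ minimizes $J_u(G)=P(G)-\int_G|\nabla u|$ among all $G$ with $E_0\subset G\Subset U$.

**(F2)** $E_t$ is a connected minimizing hull with $C^{1,\alpha}$ boundary, and $P(E_t)=e^tP(E_0)$. For almost every $t$, $H=|\nabla u|$ almost everywhere on $\partial E_t$. As $t'\downarrow t\ge0$, the sets $E_{t'}$ converge in $L^1$ to the smallest strictly minimizing hull containing $E_t$.

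**(F3)** (Uniqueness, [HI, Theorem 2.2].) Let $v:U\to[0,T]$ be locally Lipschitz and vanish on $E_0$. If the sets $\{v<t\}$, $0<t\le T$, are precompact and minimize $J_v$, then $v=\min\{u,T\}$.

**(F4)** (Geroch monotonicity, [HI, 5.8].) If $\partial E_{t'}$ is connected for $0<t'<t$, then
$$
m_\lambda(\partial E_t)\ge m_\lambda(\partial E_0)+(16\pi)^{-3/2}\int_0^tP(E_{t'})^{1/2}\int_{\partial E_{t'}}(R-6\lambda)\,dt' .
$$
This is stated in [HI] for $\lambda=0$. The general case follows from $P(E_t)=e^tP(E_0)$.

Our existence theorem in closed manifolds is the following.

**Theorem 3.1.** *Suppose that $(N,g)$ is closed, has $R\ge6\lambda\ge0$, and contains no closed embedded minimal surface of area less than $a$. Suppose that $E_0$ is a connected open $a$-hull with nonempty $C^{1,1}$ boundary and $m_\lambda(\partial E_0)\ge0$. Put $P_0=P(E_0)$ and $T_a=\log(a/P_0)$.*

*Then there are an open set $\Omega\supset\overline{E_0}$ and a proper locally Lipschitz function $u:\Omega\to[0,T_a)$, vanishing on $E_0$, such that $E_t=\{u<t\}$ satisfies*
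$$
E_t\in\mathcal A(E_0),\qquad P(E_t)=e^tP_0\qquad(0<t<T_a).
$$
*Moreover,*
$$
m_\lambda(\partial E_0)+(16\pi)^{-3/2}P_0^{1/2}\int_\Omega(R-6\lambda)|\nabla u|\le\mu_\lambda(a),\tag{3.1}
$$
$$
\int_\Omega|\nabla u|^3\le16\pi T_a.\tag{3.2}
$$

*Proof.* A *conical extension* of a compact set $K\subset N$ is a connected open set $U\supset K$ in $N$ with a metric $\tilde g$ as above, such that $\tilde g\ge g$ on $U$ and $\tilde g=g$ near $K$. Every connected open $U\supset K$ with smooth nonempty boundary carries such a metric. Indeed, if $y$ is the distance to $\partial U$, patch $g$ to the cone $y^{-4}dy^2+y^{-2}g|_{\partial U}$ where $y$ is small.

A *partial flow of length* $T\le T_a$ is a family $(E_t)_{0<t<T}$ of open subsets of $N$ such that:

(i) for every $T'<T$, the sets $E_t$ with $t\le T'$ are those of the weak flow from the minimizing hull $E_0$ in some conical extension of $\overline{E_{T'}}$;

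(ii) each $E_t$ is an $a$-hull, and $E_{t'}\in\mathcal A(E_t)$ for $0\le t\le t'<T$.

A partial flow determines a function $u$ on $\bigcup E_t$. The empty family is a partial flow of length zero, and the union of a chain of partial flows is a partial flow. So there is a maximal one. Let $T$ be its length.

*Step 1. The surfaces $\partial E_t$ are connected.* Suppose that $\partial E_t$ is a disjoint union of nonempty closed surfaces $S_1$ and $S_2$. Let $C_1,C_2$ be thin disjoint collars of them outside $E_t$. In the connected open set $C_1\cup\overline{E_t}\cup C_2$, minimize the relative perimeter among sets $G$ with $C_1\subset G\subset C_1\cup E_t$.

Since $E_t$ is a minimizing hull, (2.1) shows that intersecting a local competitor near $S_2$ with $E_t$ does not increase its perimeter. The same holds for the complement of a local competitor near $S_1$. So the minimizer is locally perimeter minimizing without any constraint. Its boundary is a nonempty closed embedded minimal surface of area at most $|S_1|<a$, a contradiction. (Compare the connectedness arguments in [HI] and [LN].)

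Now (F4) applies. It gives $m_\lambda(\partial E_t)\ge0$, and so $\int_{\partial E_t}H^2\le16\pi$. By the coarea formula, $\int|\nabla u|^3\le16\pi T$. If $T=T_a$, then (3.1) follows from (F4) by letting $t\to T_a$, and we are done. We assume $T<T_a$ and extend the flow.

*Step 2. The jump.* Put $E_T=E_0\cup\bigcup_{t<T}E_t$. By Lemma 2.2, $E_T\in\mathcal A(E_t)$ for $t<T$. So every $G\in\mathcal A(E_T)$ has $P(G)\ge e^TP_0$, whereas $P(E_T)\le e^TP_0$ by lower semicontinuity. Thus $E_T$ is an $a$-hull with perimeter $e^TP_0$.

Among the members of $\mathcal A(E_T)$ with this perimeter, choose $F$ of largest volume. Then
$$
G\in\mathcal A(F),\ \ P(G)\le P(F)\quad\Longrightarrow\quad G=F.\tag{3.3}
$$
Lemma 2.3(a) gives
$$
P(G)\ge P(E_t)\quad\text{if }E_t\subset G\subset F,\ \ 0\le t\le T.\tag{3.4}
$$
Let $E_0\subset G\subset F$. By (3.4) and (2.1), $P(G\cap E_t)\le P(G)$. Using $G\cap E_t$ in (F1) and letting $t\to T$, we obtain
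$$
P(F)\le P(G)+\int_{E_T\setminus G}|\nabla u|.
$$
For $T=0$ this is just (3.4).

Let $K$ be the support of $F$. Since $|\nabla u|\in L^3(E_T)$, Lemma 2.4 shows that $F$ has positive lower density at every point of $K\setminus\overline{E_0}$. By the Lebesgue density theorem, $|K\setminus F|=0$. Also $K\ne N$, because $P(F)>0$.

*Step 3. A new conical extension.* Choose $\eta>0$ with $P(F)+3\eta<a$, and take $\beta$ from Lemma 2.1 with $F_0=F$. Choose an open set $U\supset K$ with smooth nonempty boundary and $|U\setminus F|<\beta$. By (3.4), $F$ lies in the component of $U$ containing $E_T$, so we may take $U$ connected. Make $(U,\tilde g)$ a conical extension of $K$, with $\tilde g=g$ on an open set $V\supset K$.

If $F\subset G\Subset U$ and $P(G)\le P(F)$, then $G\in\mathcal A(F)$ by Lemma 2.1, so $G=F$ by (3.3). Since $\tilde g\ge g$, it follows that $F$ is a strictly minimizing hull in $(U,\tilde g)$. By (2.1) and (3.4), each $E_t$ with $0\le t\le T$ is then a minimizing hull there. As $P(F)=P(E_T)$, the set $F$ is the smallest strictly minimizing hull containing $E_T$.

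Let $\tilde E_t$ be the weak flow from $E_0$ in $(U,\tilde g)$. For $T'<T$, extend $v=\min\{u,T'\}$ to $U$ by the constant $T'$. For $0<t\le T'$ and $E_0\subset G\Subset U$ we have
$$
J_v(G)\ge J_v(G\cap E_{T'})\ge J_v(E_t).
$$
The first inequality holds because $E_{T'}$ is a minimizing hull and $\nabla v=0$ almost everywhere outside it. The second holds by (i). So (F3) gives $\tilde E_t=E_t$ for all $t\le T$.

By (F2), $\tilde E_t\to F$ in $L^1$ as $t\downarrow T$. By (F1) and Lemma 2.4, $\tilde E_t$ lies in any given neighborhood of $K$ once $t$ is close to $T$. In particular $\tilde E_t\Subset V$, so (i) holds slightly beyond $T$.

*Step 4. Property (ii) persists.* Let $T<t\le t'$, with $t'$ so close to $T$ that $\tilde E_{t'}\Subset V$ and $P(\tilde E_{t'})<P(F)+\eta$. Lemma 2.1 gives a path $G_\theta$ from $F$ to $\tilde E_{t'}$ with perimeter less than $P(F)+2\eta$. So $\tilde E_{t'}\in\mathcal A(F)$. Since $P(G_\theta\cap\tilde E_t)\ge P(F)$, (2.1) gives $P(G_\theta\cup\tilde E_t)<P(F)+3\eta$. So also $\tilde E_{t'}\in\mathcal A(\tilde E_t)$.

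Suppose that $t_j\downarrow T$ and that no $\tilde E_{t_j}$ is an $a$-hull. Let $G_j$ minimize perimeter on $\mathcal A(\tilde E_{t_j})\subset\mathcal A(F)$, so that $P(G_j)<P(\tilde E_{t_j})$. By Lemma 2.2 and (3.3), $G_j\to F$ in $L^1$. By Lemma 2.3(a), Lemma 2.4 applies to $G_j$ with $f=0$ in all small balls disjoint from $\tilde E_{t_j}$. Hence $G_j\Subset V$ for large $j$. This is impossible, since $\tilde E_{t_j}$ is a minimizing hull in $(U,\tilde g)$.

We have extended the maximal partial flow, a contradiction. Therefore $T=T_a$. ∎

## 4. Neck analysis

From now on $(M,g)$ is an exterior region with $R\ge6$. On a two-sided surface with second fundamental form $\mathrm{II}$ and Gauss curvature $K$, the Jacobi operator is
$$
L=-\Delta-q,\qquad 2q=R-2K+H^2+|\mathrm{II}|^2.\tag{4.1}
$$
Each component of $\partial M$ is stable. Testing with the constant function shows that it is a sphere of area at most $4\pi/3$, with strict inequality if it is strictly stable.

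For a metric $\gamma$ and a positive function $\varphi$ on a surface, put
$$
S(\gamma,\varphi)=2K_\gamma-2\varphi^{-1}\Delta_\gamma\varphi .
$$

**Lemma 4.1.** *A collar of $\partial M$ can be written as $\partial M\times[0,\delta]$ with $g=\varphi_z^2dz^2+\gamma_z$, so that each leaf has constant mean curvature $h(z)$ and $0<h(z)\le C_0z$ for $z>0$. Moreover $S(\gamma_0,\varphi_0)\ge6$, with strict inequality on strictly stable components.*

*Proof.* Work on one component. Let $\lambda_1\ge0$ and $\phi>0$ be the first eigenvalue and eigenfunction of $L$. The map $(v,h)\mapsto(Lv-h,\int v\phi)$, with $h\in\mathbb R$, is Fredholm of index zero. Pairing with $\phi$ shows that it is injective.

Extend $g$ smoothly across the boundary. The implicit function theorem gives normal graphs $v_z$ with constant mean curvature $h(z)$ and $\int v_z\phi=z$. Their initial speed satisfies $L\varphi_0=h'(0)=\lambda_1/\int\phi$. So $\varphi_0$ is a positive multiple of $L^{-1}1$ or of $\phi$. It is therefore positive, and the graphs foliate a collar. By (4.1),
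$$
S(\gamma_0,\varphi_0)=R+|\mathrm{II}|^2+2h'(0)/\varphi_0 .
$$

Since $L\varphi_z=h'(z)$, a leaf with $h=0$ and $h'\ge0$ is a stable minimal surface. No such leaf has $z>0$. As $\partial M$ locally minimizes area, it follows that $h(\delta)>0$ for some small $\delta$. Then $h$ has no zero in $(0,\delta)$, because the largest one would have $h'\ge0$. ∎

We now stretch this collar and cap it off. The cap is an adaptation of the construction of Mantoulidis and Schoen [MS].

**Lemma 4.2.** *For small $\epsilon>0$ there is a closed oriented manifold $(N_\epsilon,g_\epsilon)$, obtained by replacing each component of $\{z<\epsilon\}$ with a ball. There is a function $s$ on these balls and the remaining collar, equal to $z$ on the latter, such that:*

(a) *$R\ge6\lambda_\epsilon$ on $N_\epsilon$, where $\lambda_\epsilon=1-C\epsilon$;*

(b) *the level sets of $s$ consist of spheres with positive mean curvature, which shrink to a point in each ball;*

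(c) *$\{-1/\epsilon\le s\le\delta\}=\partial M\times[-1/\epsilon,\delta]$, and there $g_\epsilon=\varphi_{z(s)}^2ds^2+\gamma_{z(s)}$ with $z(s)>0$ and $0<z'(s)\le1$;*

(d) *if $\partial M$ is strictly stable, then $R\ge6+c$ on $\{-1\le s\le-\epsilon\}$.*

*The constants $C,c>0$ do not depend on $\epsilon$.*

*Proof.* Any metric $\varphi_z^2dz^2+\gamma_z$ has scalar curvature $R=S-2\varphi^{-1}\partial_zH-H^2-|\mathrm{II}|^2$. Hence, for a positive function $\sigma(z)$, the metric $\sigma^{-2}\varphi_z^2dz^2+\gamma_z$ has leaves of mean curvature $\sigma H$ and scalar curvature
$$
R_\sigma=(1-\sigma^2)S+\sigma^2R-(\sigma^2)'H/\varphi.\tag{4.2}
$$
Choose $z_1>0$ and a smooth nondecreasing function $\psi$ with $\psi=0$ for $z\le2z_1$, $\psi=1$ for $z\ge\epsilon$, and $z\psi'\le\epsilon$. This is possible because $\int_0dz/z$ diverges. On $[0,\epsilon]$ we have $S>6-C\epsilon$.

Next we replace the family $(\gamma_z,\varphi_z)$ below $z_1/2$, one component at a time. Write its value at $z_1/2$ as $(e^{2v}g_*,\varphi)$, with $g_*$ round of curvature one. For $0\le\theta\le1$,
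$$
\begin{aligned}
e^{2\theta v}S(e^{2\theta v}g_*,\varphi^\theta)&=2-2\theta\Delta_*(v+\log\varphi)-2\theta^2|\nabla\log\varphi|_*^2\\
&\ge2(1-\theta)+\theta e^{2v}S(e^{2v}g_*,\varphi)>0.
\end{aligned}
$$
Fix $k>2\max|v|$ and a small $b>0$, and put $\rho_0=(be^{-k})^{1/2}<1/2$. Traverse in turn the paths
$$
\begin{aligned}
&(\rho^2g_*,1),&&\rho_0/2\le\rho\le\rho_0;\\
&(be^{k(\theta-1)+2\theta v}g_*,\varphi^\theta),&&0\le\theta\le1;\\
&(\xi e^{2v}g_*,\varphi),&&b\le\xi\le1,
\end{aligned}
$$
and then the original family. For small $b$, this path satisfies $S>6-C\epsilon$ and $\operatorname{tr}_\gamma\partial_z\gamma>0$, where we again call the parameter $z$. Both conditions survive smoothing in $z$ near the corners, which we do within $\{z<z_1\}$.

Now set $\sigma^2=\sigma_0^2+(1-\sigma_0^2)\psi$, and define $s$ by $ds=dz/\sigma$ and $s=z$ for $z\ge\epsilon$. On $[z_1,\epsilon]$ the last term of (4.2) is $O(\epsilon)$, since $H\le C_0z$. On $\{z\le z_1\}$ we have $R_\sigma\to S$ uniformly as $\sigma_0\to0$. So (a) and (c) hold for small $\sigma_0$.

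At its lower end the metric is $ds^2+f(s)^2g_*$, with $f<1/2$ and $f'=\sigma_0$. Continue $f$ backward as a smooth increasing concave function. Arrange that, outside a short interval on which $f'\le2\sigma_0$, it is the profile of a round cap of curvature greater than one. Then $R=2(1-f'^2)/f^2-4f''/f\ge6$ on the added part, and (b) holds.

Finally, $\sigma(z)>1/2$ implies $s(z)\ge\epsilon-2\epsilon+2\min\{z,\epsilon\}>-\epsilon$. So $\sigma\le1/2$ on $\{s\le-\epsilon\}$, and (d) follows from (4.2) and Lemma 4.1. ∎

We extend $s$ to the rest of $N_\epsilon$ by the constant $\delta$. On $M$ itself we write $s=z$, extended in the same way. The next lemma follows an idea of Song [S2] for cylindrical ends.

**Lemma 4.3.** *There is $\tau_0\in(0,\delta)$ with the following property. Suppose that $0<\epsilon\le\tau\le\tau_0$, and that $\Gamma$ is a closed connected embedded $C^{1,1}$ surface in $N_\epsilon$ or in the interior of $M$. Suppose that $|\Gamma|\le5\pi$, that $|H|\le C_0\tau$, and that $H=0$ on $\{s>\tau\}$. Then $\Gamma$ does not meet both $\{s\le\tau\}$ and $\{s=\delta\}$.*

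*Proof.* Suppose that $\Gamma_j$ are counterexamples with $\tau_j\to0$. The metrics in Lemma 4.2(c) are uniformly positive and uniformly bounded in $C^1$. So the monotonicity formula gives a uniform lower area bound for $\Gamma_j$ in a unit ball around each of its points in a neck. Since $\Gamma_j$ is connected, $s\ge-\ell$ on $\Gamma_j$ for a fixed $\ell$.

Let $\vartheta$ be the sine of the angle between $\Gamma_j$ and the leaves, and let $H_s$ be the mean curvature of the leaves. Then
$$
\operatorname{div}_{\Gamma_j}\partial_s=\tfrac12\operatorname{tr}_{\Gamma_j}\partial_sg_\epsilon\le\varphi H_s+\kappa\vartheta^2
$$
with a fixed $\kappa$. There is no term linear in $\vartheta$, because $\partial_sg_\epsilon$ has no mixed components.

Fix $r<\delta/2$. Let $\zeta(s)$ equal $1$ for $s\le r$, vanish for $s\ge2r$, and be linear in between. The field $X=e^{-\kappa s}\zeta\partial_s$ satisfies
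$$
\operatorname{div}_{\Gamma_j}X\le e^{-\kappa s}\big(\zeta'\vartheta^2+\zeta\varphi H_s\big).
$$
For $\tau_j<r$ we have $H_s\le Cr$ on the part of $\Gamma_j$ where $X\neq0$, and $|\int_{\Gamma_j}\operatorname{div}_{\Gamma_j}X|\le C\tau_j$. Therefore
$$
\int_{\Gamma_j\cap\{r<s<2r\}}\vartheta^2\le Cr^2.\tag{4.3}
$$

A subsequence converges on the open interior of $M$ to a stationary varifold $V$ of finite mass, which also satisfies (4.3). By monotonicity, $V$ has density at least one on its support, and this support meets every interior leaf in the collar of some component $\Sigma$ of $\partial M$.

Regard $V$ as a varifold in a smooth extension of $M$, with no mass on $\partial M$. It is stationary there as well. Indeed, cutting off a test field between $z=r$ and $z=2r$ produces an error at most
$$
\frac Cr\int_{\{r<z<2r\}}\vartheta\,dV\le C\,\|V\|(\{r<z<2r\})^{1/2},
$$
which tends to zero with $r$.

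The support of $V$ lies on one side of the minimal surface $\Sigma$ and touches it. By the strong maximum principle [SW], it contains $\Sigma$. By upper semicontinuity, the density is at least one at every point of $\Sigma$. So $\|V\|(\Sigma)>0$, a contradiction. ∎

**Corollary 4.4.** *For $\epsilon\le\tau_0$, the closed embedded minimal surfaces of area at most $5\pi$ in $N_\epsilon$ and in the interior of $M$ are the same. Each connected one is unstable and separates $N_\epsilon$.*

*Proof.* The leaves are strictly mean convex, so no closed minimal surface lies in $\{s<\delta\}$. By Lemma 4.3, the surfaces in question lie in $\{s>\tau_0\}$, where the two metrics agree. They are unstable by Definition 1.1. If one did not separate, minimizing area in its class in $H_2(N_\epsilon;\mathbb Z_2)$ would produce a stable one. ∎

Let $\Sigma_\tau$ be the leaf $\{z=\tau\}$ next to $\Sigma_b$. Let $D_\tau\subset N_\epsilon$ be the component of $\{s<\tau\}$ which it bounds.

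**Corollary 4.5.** *Suppose that $\epsilon\le\tau\le\tau_0$ and $|\Sigma_\tau|<a<\min\{A_c,5\pi\}$. Then $D_\tau$ is an $a$-hull in $N_\epsilon$.*

*Proof.* By Corollary 4.4, $N_\epsilon$ has no closed embedded minimal surface of area at most $a$. So $W>a$ by Theorem 2.5(a). The leaves of $s$ give $w(\emptyset,D_\tau)=|\Sigma_\tau|<a$. Hence $N_\epsilon\notin\mathcal A(D_\tau)$.

Let $F$ minimize perimeter on $\mathcal A(D_\tau)$, and apply Lemma 2.3(b). Every component of $\partial F$ meets $\Sigma_\tau$, since otherwise it would be minimal with area less than $a$. By Lemma 4.3 it lies in $\{s<\delta\}$. The maximum principle, applied where $s$ is largest, shows that it lies in $\Sigma_\tau$. Since $F\ne N_\epsilon$, we get $F=D_\tau$. ∎

## 5. Penrose inequality

*Proof of Theorem 1.1.* If $A_c\le A_b$, then (1.2) follows from $A_b\le4\pi/3$. Otherwise let $A_b<a<\min\{A_c,5\pi\}$; at this stage $A_c$ may be infinite. For small $\tau$ and $\epsilon\le\tau$, Corollaries 4.4 and 4.5 allow us to apply Theorem 3.1 to $D_\tau\subset N_\epsilon$. It gives
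$$
m_{\lambda_\epsilon}(\Sigma_\tau)\le\mu_{\lambda_\epsilon}(a).
$$
Letting $\epsilon\to0$ and then $\tau\to0$, we obtain $\mu_1(A_b)\le\mu_1(a)$. That is,
$$
\big(\sqrt a-\sqrt{A_b}\big)\big(4\pi-a-\sqrt{aA_b}-A_b\big)\ge0.
$$
Letting $a$ increase shows that $A_c<4\pi$ and proves (1.2).

By Corollary 4.4 and Theorem 2.5(b), $A_c$ is attained by a connected separating surface $\Sigma_c$ of index one, and
$$
A_c=W(N_\epsilon).\tag{5.1}
$$
Let $M_1$ be the side of $\Sigma_c$ in $M$ which contains $\Sigma_b$. Its boundary is minimal, so we can minimize area in $M_1$ in the mod 2 homology class of $\Sigma_c$. The minimizer has no interior component, so it is $\Sigma_c$ or $\partial M_1\setminus\Sigma_c$. Since $\Sigma_c$ is unstable, it is the latter, and $A_b<A_c$.

Finally, let $M$ be the double of (1.1), written as $dy^2+r(y)^2g_{S^2}$ with $|y|\le\ell$ and $r(0)=r_c$. Its boundary is strictly stable. On a closed connected embedded minimal surface, rotations induce Jacobi fields with integral zero. If the surface is stable, these fields vanish, so the surface is a slice. The only interior minimal slice is unstable. Thus $M$ is an exterior region with $A_c\le4\pi r_c^2$.

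We prove the reverse inequality. We have $r'^2=(r-r_b)(r_c-r)(r+r_b+r_c)/r$. Substituting $r=r_b+(r_c-r_b)x\ge r_cx$ and using $r_c(r_b+r_c)<1$, we find
$$
\ell=\int_0^1\sqrt{\frac r{r+r_b+r_c}}\,\frac{dx}{\sqrt{x(1-x)}}\ge\sqrt{\frac{r_c}{r_b+r_c}}\int_0^1\frac{dx}{\sqrt{1-x^2}}>\frac{\pi r_c}2 .
$$
Also $r'^2\le1-r^2/r_c^2$, so $r(y)\ge r_c\cos(y/r_c)$ for $|y|<\pi r_c/2$. This region therefore maps by a 1-Lipschitz diffeomorphism onto the round 3-sphere of radius $r_c$ with its poles removed. Along any path from $\emptyset$ to $N_\epsilon$, some set has an image of half the total volume. The spherical isoperimetric inequality and (5.1) give $A_c\ge4\pi r_c^2$. So equality holds in (1.2). ∎

For rigidity we use Bray's monotonicity along stable constant mean curvature spheres [Br], in a form close to [MNu].

**Lemma 5.1.** *Suppose that spheres $S_\tau$, $0\le\tau\le\tau_1$, foliate a region with $R\ge6$ and have constant mean curvature $h(\tau)$, positive for $\tau>0$. Suppose that $Q(f)=\int fLf$ is positive definite on functions of mean zero. Then $m_1(S_\tau)$ is nondecreasing. If it is a constant $m$, the region is isometric to an annulus in (1.1).*

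*Proof.* Let $\varphi$ be the lapse, $\bar\varphi$ its mean, and $A=|S_\tau|$. From $L\varphi=h'$ we get $Q(\varphi-\bar\varphi)=-h'A\bar\varphi-\bar\varphi^2\int q$. Combining this with $A'=h\bar\varphi A$, (4.1) and the Gauss–Bonnet theorem gives
$$
(16\pi)^{3/2}\frac d{d\tau}m_1(S_\tau)=A^{1/2}h\Big(\bar\varphi\int_{S_\tau}\big(R-6+|\mathring{\mathrm{II}}|^2\big)+\frac2{\bar\varphi}\,Q(\varphi-\bar\varphi)\Big).
$$
If this vanishes, then $R=6$, the leaves are umbilic, and $\varphi$ is constant on each leaf. Then $q$ and $K$ are also constant on each leaf. So $g=dy^2+r(y)^2g_{S^2}$, and $m_1=m$ reads $r'^2=1-r^2-2m/r$. ∎

*Proof of Theorem 1.2.* Put $m=\mu_1(A_b)=\mu_1(A_c)$, so that $A_b=4\pi r_b^2$ and $A_c=4\pi r_c^2$. In $N_\epsilon$ we use the barrier $a=A_c-\epsilon$, and we say *hull* for $a$-hull. By Theorem 3.1, every connected hull $F$ with nonempty $C^{1,1}$ boundary satisfies
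$$
m_1(\partial F)\le m+C\epsilon.\tag{5.2}
$$
Let $S$ be an interior sphere which bounds a collar of $\Sigma_b$. For small $\epsilon$ it bounds a corresponding ball $D(S)\subset N_\epsilon$. Call $S$ *admissible* if $D(S)$ is a hull for all small $\epsilon$. In that case $m_1(S)\le m$.

The leaves $\Sigma_\tau$ with small $\tau$ are admissible by Corollary 4.5. By Lemma 5.1, they sweep out an initial piece of (1.1). Let $r_1\in(r_b,r_c]$ be maximal such that the normal exponential map of $\Sigma_b$ embeds the part $\{r<r_1\}$ of (1.1) isometrically, with admissible leaves $S(r)$, $r_b<r<r_1$. This map extends to an isometric immersion of $\{r\le r_1\}$.

Suppose that $r_1<r_c$. Take any sequences $\rho_j\uparrow r_1$ and $\epsilon_j\to0$ for which $S(\rho_j)\subset\{s>\epsilon_j\}$ and $D_j=D(S(\rho_j))$ is a hull in $N_{\epsilon_j}$. By Lemma 4.2(c), the regions $\{s>-2\}$ can be identified with one fixed manifold $M'$, on which the metrics are uniformly equivalent. Let $0\le\chi\le1$ be smooth, supported in $M'$, and equal to one on $\{s\ge-1\}$. The sets $D_j$ contain a fixed open part of $M'$, so the relative isoperimetric inequality gives
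$$
\int_G\chi\le CP(G)\quad\text{whenever }G\cap D_j=\emptyset.\tag{5.3}
$$

*Step 1. If $G_j\in\mathcal A(D_j)$ and $P(G_j)-P(D_j)\to0$, then $\int_{G_j\setminus D_j}\chi\to0$.*

Choose $\eta_j\downarrow0$ with $P(G_j)-P(D_j)=o(\eta_j)$. Let $F_j$ minimize $P(G)-\eta_j\int_G\chi$ on $\mathcal A(D_j)$. Then
$$
0\le P(F_j)-P(D_j)\le C\eta_j,\qquad\int_{G_j\setminus D_j}\chi\le\int_{F_j\setminus D_j}\chi+o(1).
$$
By Lemma 2.3, $F_j$ is a $C^{1,1}$ hull. A component $G$ of $F_j$ disjoint from $D_j$ would have $P(G)\le\eta_j\int_G\chi$, contrary to (5.3). So $F_j$ is connected.

Its mean curvature is at most $\eta_j$ away from $\partial D_j$. The mean curvature of $\partial D_j$ is a constant bounded away from zero, and $m_1(\partial D_j)=m$. Hence
$$
m_1(\partial F_j)\ge m+c\,|\partial D_j\setminus\partial F_j|-o(1).
$$
By (5.2), $|\partial D_j\setminus\partial F_j|\to0$. Then $|\partial F_j\setminus\partial D_j|\to0$ as well, so $P(F_j\setminus D_j)\to0$. Now apply (5.3).

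*Step 2. The last leaf $S(r_1)$ does not touch $\partial M$.*

Suppose that it touches a component $\Sigma$ at a point $p$. Necessarily $\Sigma\ne\Sigma_b$. Put $Z=\Sigma\times(-1,0)\subset M'$, and let $u_j$ be the flow from $D_j$ given by Theorem 3.1. By Step 1 and a diagonal argument, there is a small fixed $t>0$ such that $\{u_j<t\}$ covers at most half of $Z$ for all large $j$.

Extend $v_j=\min\{u_j,t\}$ by the constant $t$. By (3.2), a subsequence converges weakly in $W^{1,3}(M')$ to a function $v$. Both $m_{\lambda_{\epsilon_j}}(\partial D_j)$ and $\mu_{\lambda_{\epsilon_j}}(A_c-\epsilon_j)$ tend to $m$. So (3.1) and Lemma 4.2(d) show that $\nabla v=0$ on $Z$. Hence $v=t$ on $Z$, while $v=0$ on the collar $\{r<r_1\}$.

Both sets have density $1/2$ at $p$. This contradicts the Poincaré inequality
$$
\frac1{|B_\rho(p)|}\int_{B_\rho(p)}|v-\bar v|\le C\|\nabla v\|_{L^3(B_\rho(p))},
$$
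whose right side tends to zero with $\rho$.

*Step 3. The last leaf is embedded.*

At a point of self-contact the collar $\{r<r_1\}$ would have density one, with two sheets of boundary. Adding a suitable small fixed ball $B$ there would reduce $P(D_j)$ for large $j$. Growing $B$ from its center gives a path with perimeter at most $P(D_j)+P(B)<A_c-\epsilon_j$. This is impossible, since $D_j$ is a hull.

*Step 4. The foliation continues.*

On $S_0=S(r_1)$ we have $q=2/r_1^2-6m/r_1^3$. So $L\ge6m/r_1^3$ on functions of mean zero, as in [HY]. The implicit function theorem gives a constant mean curvature foliation $S_\tau$, $0\le\tau\le\tau_1$, beyond $S_0$. For small $\tau_1$ it satisfies the hypotheses of Lemma 5.1.

We claim that $S_\tau$ is admissible for all small $\tau\ge0$. If not, there are $\tau_j\to0$, and sequences $\rho_j,\epsilon_j$ as above, such that $D(S_{\tau_j})$ is not a hull in $N_{\epsilon_j}$. Let $G_j$ minimize perimeter on $\mathcal A(D(S_{\tau_j}))$, so that $P(G_j)<|S_{\tau_j}|$. The leaves form a path from $D_j$ to $D(S_{\tau_j})$, so $G_j\in\mathcal A(D_j)$.

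By Step 1 and Lemma 2.4, $G_j$ misses a neighborhood of $S_{\tau_1}$ for large $j$. The unit normal of the foliation has positive divergence, so the divergence theorem gives
$$
P(G_j)\ge P\big(G_j\cap D(S_{\tau_1})\big)\ge|S_{\tau_j}|.
$$
This contradiction proves the claim. Thus $m_1(S_\tau)\le m=m_1(S_0)$ for small $\tau$. By Lemma 5.1 the copy of (1.1) extends beyond $r_1$ with admissible leaves, contrary to maximality.

Therefore $r_1=r_c$, and the last leaf is an immersed unstable minimal sphere of area $A_c$. If it touched $\partial M$, it would be a stable boundary component by the maximum principle. If it touched itself, it would doubly cover an embedded minimal surface of area $A_c/2$. Neither is possible, so all of (1.1) is embedded in $M$. ∎

## References

[ABM] V. Agostiniani, S. Borghini and L. Mazzieri, Mass-type invariants in the presence of a cosmological constant, arXiv:2603.01543.

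[BM] S. Borghini and L. Mazzieri, On the mass of static metrics with positive cosmological constant: II, Comm. Math. Phys. 377 (2020) 2079–2158.

[BGH] W. Boucher, G. Gibbons and G. Horowitz, Uniqueness theorem for anti-de Sitter spacetime, Phys. Rev. D 30 (1984) 2447–2451.

[Br] H. Bray, The Penrose inequality in general relativity and volume comparison theorems involving scalar curvature, Stanford Thesis, 1997.

[Br2] H. Bray, Proof of the Riemannian Penrose inequality using the positive mass theorem, J. Differential Geom. 59 (2001) 177–267.

[BBN] H. Bray, S. Brendle and A. Neves, Rigidity of area-minimizing two-spheres in three-manifolds, Comm. Anal. Geom. 18 (2010) 821–830.

[BMN] S. Brendle, F. C. Marques and A. Neves, Deformations of the hemisphere that increase scalar curvature, Invent. Math. 185 (2011) 175–197.

[BK] H. Brézis and D. Kinderlehrer, The smoothness of solutions to nonlinear variational inequalities, Indiana Univ. Math. J. 23 (1974) 831–844.

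[CL] G. Chambers and Y. Liokumovich, Existence of minimal hypersurfaces in complete manifolds of finite volume, Invent. Math. 219 (2020) 179–217.

[CLS] T. Cruz, V. Lima and A. de Sousa, Min-max minimal surfaces, horizons and electrostatic systems, J. Differential Geom. 128 (2024).

[G] G. Gibbons, Some comments on gravitational entropy and the inverse mean curvature flow, Class. Quantum Grav. 16 (1999) 1677–1687.

[HI] G. Huisken and T. Ilmanen, The inverse mean curvature flow and the Riemannian Penrose inequality, J. Differential Geom. 59 (2001) 353–437.

[HY] G. Huisken and S. T. Yau, Definition of center of mass for isolated physical systems and unique foliations by stable spheres with constant mean curvature, Invent. Math. 124 (1996) 281–311.

[LN] D. Lee and A. Neves, The Penrose inequality for asymptotically locally hyperbolic spaces with nonpositive mass, Comm. Math. Phys. 339 (2015) 327–352.

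[MS] C. Mantoulidis and R. Schoen, On the Bartnik mass of apparent horizons, Class. Quantum Grav. 32 (2015) 205002.

[MN] F. C. Marques and A. Neves, Rigidity of min-max minimal spheres in three-manifolds, Duke Math. J. 161 (2012) 2725–2752.

[MNu] D. Máximo and I. Nunes, Hawking mass and local rigidity of minimal two-spheres in three-manifolds, Comm. Anal. Geom. 21 (2013) 409–432.

[MR] L. Mazet and H. Rosenberg, Minimal hypersurfaces of least area, J. Differential Geom. 106 (2017) 283–316.

[O] OpenAI, The Penrose inequality for maximal asymptotically hyperbolic initial data, preprint, October 2026, github.com/openai/math.

[P] J. Pitts, *Existence and regularity of minimal surfaces on Riemannian manifolds*, Princeton University Press, 1981.

[QT] J. Qing and G. Tian, On the uniqueness of the foliation of spheres of constant mean curvature in asymptotically flat 3-manifolds, J. Amer. Math. Soc. 20 (2007) 1091–1110.

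[SW] B. Solomon and B. White, A strong maximum principle for varifolds that are stationary with respect to even parametric elliptic functionals, Indiana Univ. Math. J. 38 (1989) 683–691.

[S1] A. Song, Embeddedness of least area minimal hypersurfaces, J. Differential Geom. 110 (2018) 345–377.

[S2] A. Song, Existence of infinitely many minimal hypersurfaces in closed manifolds, Ann. of Math. 197 (2023) 859–895.

[Z] X. Zhou, Min-max hypersurface in manifold of positive Ricci curvature, J. Differential Geom. 105 (2017) 291–343.
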